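\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{tikz}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\CC}{\mathcal C}
\newcommand{\NN}{\mathcal N}

\begin{document}

\begin{center}
{\Large On the Rapid Decay Property of Artin Groups\\ without Edges Labelled 3}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract}

{\it\noindent
We show that an Artin group has the rapid decay property if no edge of its defining graph has label 3. In particular, every even Artin group has this property. The proof uses small cancellation geometry relative to a single standard generator.}

\section*{Introduction}

Let $\Gamma$ be a finite simple graph with vertex set $S$, whose edges carry integer labels $m(s,s')\geq2$. Put $m(s,s')=\infty$ for distinct non-adjacent vertices. The \emph{Artin group} of $\Gamma$ is
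\[
A=\big\langle\, S\ \big|\ \underbrace{ss's\cdots}_{m(s,s')}=\underbrace{s'ss'\cdots}_{m(s,s')}\ \text{ for every edge } \{s,s'\}\,\big\rangle .
\]
We call $A$ \emph{3-free} if no label equals 3. For $J\subseteq S$ let $A_J$ be the subgroup generated by $J$, and let $J^\perp$ be the set of those $s\in S\setminus J$ with $m(s,j)=2$ for all $j\in J$. We abbreviate $S\setminus\{s\}$ to $S-s$. The word length of $g\in A$ is $|g|$, and $d(g,h)=|g^{-1}h|$.

\medskip
\noindent{\bf Examples 1}
\begin{enumerate}
\item \emph{Even} Artin groups (all labels even) are 3-free. They include the right-angled ones (all labels 2).
\item Groups of \emph{extra-large type} (all labels $\geq4$) are 3-free. Groups of \emph{large type} (all labels $\geq 3$) need not be.
\item A triangle with labels $2,4,4$ defines the affine Artin group of type $\widetilde C_2$. We call the vertex set of such a triangle in $\Gamma$ a \emph{Euclidean triple}.
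\item Label the sides of a square by 4 and its diagonals by 2. The resulting even Artin group has four overlapping Euclidean triples.
\end{enumerate}

A finitely generated group has the \emph{rapid decay property} (RD) if there is a polynomial $P$ such that
\[
\|\varphi*\psi\|_2\leq P(r)\,\|\varphi\|_2\,\|\psi\|_2
\]
for all finitely supported functions $\varphi,\psi$ on the group, with $\varphi$ supported in the ball of radius $r$. The property goes back to Haagerup \cite{Ha} and Jolissaint \cite{Jo}; see \cite{Ch} for a survey.

It is an open problem whether all Artin groups have RD. It is known for right-angled Artin groups \cite{CR}, and for braid groups and Artin groups commensurable with mapping class groups \cite{BM}. Ciobanu, Holt and Rees \cite{CHR} proved it for large type, provided that $\Gamma$ has no triangle with two labels 3. It also holds for the groups of large and hyperbolic type, which are hierarchically hyperbolic \cite{HMS}. The last two results exclude commuting generators. To our knowledge the problem was open for even Artin groups, for instance for the group of Example 4.

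\subsection*{Main Theorem}

{\it Every 3-free Artin group has the rapid decay property.}

\medskip
\noindent{\bf Corollary}\\
{\it Every even Artin group has the rapid decay property. If $A$ is 3-free and $s$ is large, then the functions $\varphi$ with $\sum_g|\varphi(g)|^2(1+|g|)^{2s}<\infty$ form a dense subalgebra of $C^*_r(A)$, and its inclusion induces an isomorphism in $K$-theory.}

\medskip
The second assertion holds for every group with RD \cite{La}. There is no restriction on the rank or the cohomological dimension of $A$. We do not treat the label 3, so the Main Theorem does not contain the results of \cite{CHR,HMS}.

The basic idea is due to Juh\'asz \cite{Ju}, who used it to bound isoperimetric functions. He fixes a generator $t$, merges the regions of a van Kampen diagram that belong to one dihedral subgroup, and shrinks both the edges not labelled $t$ and the commutation bands of $t$. For 3-free groups the result is a C(4)\,\&\,T(4) diagram. We realise this reduction by an action of $A$ on a 2-complex, and use the complex to find centres of triangles in $A$.

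The reduction of RD to such centres follows Chatterji and Ruane \cite{CR}, Dru\c tu and Sapir \cite{DS}, and Sapir \cite{Sa}. Reducing a triangle to a flat one is familiar from buildings \cite{RRS}. Related coset complexes of Artin groups appear in \cite{Cha,Hu}, and complexes with the same local geometry in \cite{Che}. Geodesic words in 3-free groups were studied by rewriting in \cite{BCM,BCHMR}; we do not use those results.

\subsection*{Outline of the proof of the Main Theorem}

From now on $A$ is 3-free and $t\in S$ is fixed. We argue by induction on $|S|$. To every triple of elements of $A$ we attach a coset of a smaller Artin group, in such a way that any two of the three elements determine the coset up to polynomially many possibilities.

\subsection*{The first construction: the complex $X_t$}

Put $C=\{t\}^\perp$. For each $a\in S-t$ with $4\leq m(a,t)<\infty$ put $C_a=\{a,t\}^\perp$. Define
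\[
V=A_{S-t},\qquad E=\gen t\times A_C,\qquad F_a=A_{\{a,t\}}\times A_{C_a}.
\]
The vertices of $X=X_t(A)$ are the left cosets of these subgroups. They are of \emph{kind} $V$, $E$ or $F$, and $gF_a$ has \emph{type} $a$. A set of vertices of different kinds spans a simplex if the cosets have a common element. Each triangle is given the angle $\pi/2$ at its $E$-vertex and $\pi/4$ at the other two. These angles are the edge lengths in the links.

\medskip
\noindent{\bf Theorem A}\\
{\it The complex $X$ is simply connected, and every cycle in the link of a vertex has length at least $2\pi$.}

\medskip
This is the counterpart of \cite[Theorem A]{Ju}. We give an independent proof.

\subsection*{The second construction: taut paths}

The vertices of kinds $V$ and $F$ are called \emph{nodes}. A \emph{diagonal step} is an edge joining two nodes, and has weight $\sqrt2$. An \emph{axial step} is a path $\sigma,e,\sigma'$, where $e$ is an $E$-vertex and $\sigma\neq\sigma'$ are nodes of the same kind. It has weight 2. A concatenation of steps is \emph{taut} if it has the least possible weight among those with the same ends.

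\medskip
\noindent{\bf Theorem B}\\
{\it Let $x,y\in A$.
\begin{itemize}
\item[(a)] At most $2(2d(x,y)+1)^4$ vertices lie on taut paths from $xV$ to $yV$.
\item[(b)] If $\sigma_0,\dots,\sigma_n$ is such a path, then there are elements $g_i\in\sigma_{i-1}\cap\sigma_i$ which lie, in this order, on a geodesic from $x$ to $y$ in $A$.
\end{itemize}}

\subsection*{The third construction: centres of triangles}

Three taut paths forming a triangle can be chosen so that they either meet or enclose a flat polygon. A small polygon contains a vertex which can be recovered from each side. A large polygon determines a coset associated with a Euclidean triple, and that coset can be recovered from each side. This gives the following.

\medskip
\noindent{\bf Theorem C}\\
{\it There are a polynomial $P$ and sets $\CC_r(x,y)$, defined for $r\geq1$ and $x,y\in A$ with $d(x,y)\leq r$, whose members are left cosets of $V$, of $E$, of the $F_a$, or of the groups $A_{J\cup J^\perp}$ with $J$ a Euclidean triple, such that:
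\begin{itemize}
\item[(i)] $\CC_r(gx,gy)=g\,\CC_r(x,y)$ for all $g\in A$;
\item[(ii)] $|\CC_r(x,y)|\leq P(r)$;
\item[(iii)] $\CC_r(x,y)\cap\CC_r(y,z)\cap\CC_r(z,x)\neq\emptyset$ whenever $x,y,z$ are pairwise at distance at most $r$.
\end{itemize}}

\noindent{\bf Proposition 1}\\
{\it Suppose that there are sets $\CC_r(x,y)$ satisfying (i)--(iii) whose members are left cosets of subgroups $A_J$ with RD. Then $A$ has RD.}

\subsection*{Proof of the Main Theorem}

Free groups have RD \cite{Ha}. The property passes to direct products and is invariant under commensurability \cite{Jo}. An Artin group with at most two generators is free or is virtually the product of a free group and $\mathbb Z$, so it has RD. The Artin group of type $\widetilde C_2$ has finite index in the mapping class group of the five-punctured sphere \cite{CC}, so it has RD by \cite{BM}.

Let $|S|\geq3$ and assume that $A_J$ has RD for all $J\subsetneq S$. By the above we may suppose that $S$ is not a Euclidean triple, and that $S\neq J\cup J^\perp$ whenever $\emptyset\neq J\subsetneq S$. Then every subgroup listed in Theorem C is generated by a proper subset of $S$. Proposition 1 shows that $A$ has RD.\hfill$\Box$

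\medskip
The paper is arranged as follows.
\begin{description}
\item[Section 1] contains the quoted results, two lemmas on diagrams, and the proof of Proposition 1.
\item[Section 2] describes the links of $X$ and proves Theorem A.
\item[Section 3] treats taut paths and proves Theorem B.
\item[Section 4] attaches a coset to each cycle of length $2\pi$ around a $V$-vertex.
\item[Section 5] proves Theorem C.
\end{description}

\section{Preliminary Results}

\subsection{Quoted results on Artin groups}

\begin{lemma}\label{parab}
Let $J,K\subseteq S$.
\begin{itemize}
\item[(a)] {\rm\cite{vdL}} $A_J$ is the Artin group of the subgraph spanned by $J$, and $A_J\cap A_K=A_{J\cap K}$.
\item[(b)] {\rm\cite{CP}} Every geodesic word for an element of $A_J$ uses only letters of $J^{\pm1}$.
\item[(c)] {\rm\cite{GP,CP}} There is a map $\pi_J:A\to A_J$ such that $\pi_J(hg)=h\pi_J(g)$ and $d(\pi_J(g),\pi_J(g'))\leq d(g,g')$ for all $h\in A_J$ and $g,g'\in A$.
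\end{itemize}
\end{lemma}

The map in (c) is obtained by lifting the Godelle--Paris retraction of Salvetti complexes to the universal covers. That retraction is equivariant under the Coxeter group of $J$, and it sends each edge to an edge or a vertex.

We use (a) and (b) freely. They show that $s^k\notin A_{S-s}$ for $k\neq0$, and that word length is additive on a product $A_J\times A_K$ with $K\subseteq J^\perp$.

\begin{lemma}\label{dihedral}
Let $m=m(a,t)<\infty$ and let $w$ be a non-empty reduced word in $a^{\pm1},t^{\pm1}$.
\begin{itemize}
\item[(a)] {\rm\cite{AS}} If $w=1$ in $A$, then $w$ has at least $2m$ syllables.
\item[(b)] {\rm\cite{MM}} If $w$ has at most $m$ syllables, then $w$ is geodesic.
\end{itemize}
\end{lemma}

For (b), the criterion of \cite{MM} says that $w$ is geodesic if the lengths of its longest positive and longest negative alternating subwords add up to at most $m$. This sum is at most the number of syllables.

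\subsection{Diagrams}

In this subsection we assume that $X$ satisfies the conclusion of Theorem A. Every closed edge path then bounds a \emph{diagram}: a finite contractible planar 2-complex $D$ with a combinatorial map to $X$. Its \emph{area} is the number of its triangles. It is \emph{reduced} if the induced maps of links are locally injective. Diagrams of least area are reduced. The curvature of a vertex $\sigma$ of $D$ is
\[
\kappa(\sigma)=2\pi-\pi\chi(\Lk_D\sigma)-\operatorname{length}(\Lk_D\sigma),
\]
and the Gauss--Bonnet formula states that $\sum_\sigma\kappa(\sigma)=2\pi$; see \cite{MW}.

Let $D$ be reduced and not a point. The curvature of an interior vertex is non-positive, and it is a multiple of $\pi/2$ because the links of $X$ are bipartite. Cut vertices have non-positive curvature. So a vertex has positive curvature exactly when its link is a point (a \emph{tip}, $\kappa=\pi$) or an arc of length less than $\pi$ (and then $\kappa\leq3\pi/4$).

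Suppose that the boundary of $D$ is a concatenation of several paths. We call their ends \emph{marked}. An unmarked vertex of positive curvature is \emph{exposed}.

Let $\rho_0,\sigma,\rho_n$ be consecutive vertices of an edge path. Suppose that $\rho_0,\dots,\rho_n$ is a non-backtracking path of length less than $\pi$ in $\Lk\sigma$, where $n=0$ is allowed. By Theorem A there is at most one such path with given ends. To \emph{push} the edge path off $\sigma$ is to replace $\rho_0,\sigma,\rho_n$ by $\rho_0,\dots,\rho_n$. A boundary path of $D$ can be pushed off any exposed vertex, and this removes $n$ triangles from $D$.

\begin{lemma}\label{bigon}
If a reduced diagram $D$ for $PQ^{-1}$ has no exposed vertex, then $P=Q$.
\end{lemma}

\begin{proof}
Suppose that $D$ is not a point. By Gauss--Bonnet the marked vertices are two distinct tips, and all other vertices have curvature zero. If the link of a vertex of curvature zero has an isolated point, then it consists of exactly two points. Starting at one tip, we see that $D$ is an arc ending at the other.
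\end{proof}

Let $\mathbb T$ be the triangulation of the plane with vertex set $\mathbb Z^2$ whose edges are the horizontal and vertical unit segments and the diagonals joining points with even coordinate sum. The points with odd coordinate sum have kind $E$. The remaining points have kinds $V$ and $F$, alternating along each diagonal; either assignment is allowed. For integers $0\leq q\leq p$ with $p\geq1$, the \emph{dart} $\Delta(p,q)$ is the polygon with vertices
\[
(0,0),\quad(p+q,0),\quad(p,q),\quad(p,p).
\]
Its three \emph{sides} are the segment from $(0,0)$ to $(p,p)$, the segment from $(0,0)$ to $(p+q,0)$, and the rest of the boundary. For $q=0$ and for $q=p$ it is a triangle. See Figure 1.

\begin{center}
\begin{tikzpicture}[scale=.55]
\draw[thick] (0,0)--(8,0)--(6,2)--(6,6)--cycle;
\draw[dashed] (6,0)--(6,2);
\fill (6,0) circle(.12);
\node[below] at (0,0) {$(0,0)$};
\node[below] at (5.6,0) {$(p,0)$};
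\node[right] at (8,0) {$(p+q,0)$};
\node[right] at (6,2.3) {$(p,q)$};
\node[right] at (6,6) {$(p,p)$};
\end{tikzpicture}

Figure 1
\end{center}

\begin{lemma}\label{trigon}
Let $D$ be a reduced diagram for $P_1P_2P_3$ with no exposed vertex. Then either some vertex lies on all three paths, or $D$ contains a dart whose three sides lie on $P_1,P_2,P_3$ in some order.
\end{lemma}

\begin{proof}
Assume that no vertex of $D$ lies on all three paths. If a marked vertex is a tip, delete it together with its edge, and mark the other end of that edge. Repeat this as long as possible. The three marked vertices remain distinct, and no exposed vertex is created.

Each marked vertex now has curvature at most $3\pi/4$. So all three have positive curvature, and their links are arcs. Suppose that $D$ has a cut vertex. It splits $D$ into two subdiagrams, one of which contains at most one marked vertex. The total curvature of that subdiagram is at most $\pi+3\pi/4$, a contradiction. Hence $D$ is a disc.

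Let $\alpha_1,\alpha_2,\alpha_3\geq\pi/4$ be the angles at the marked vertices. By Gauss--Bonnet, the curvatures of the other vertices add up to $\alpha_1+\alpha_2+\alpha_3-\pi\geq-\pi/4$. So every interior vertex has curvature zero, and there are two possibilities. Either the $\alpha_i$ are $\pi/4,\pi/4,\pi/2$ and all other boundary angles are $\pi$, or all $\alpha_i$ equal $\pi/4$ and all other boundary angles are $\pi$, apart from a single angle $5\pi/4$.

Develop $D$ into $\mathbb T$. At an angle $\pi/4$, one edge is diagonal and the other is not. Hence in both cases the boundary of $D$ is mapped bijectively onto the boundary of a dart, up to a symmetry of $\mathbb T$. An immersion of a disc in the plane which is injective on the boundary is an embedding.
\end{proof}

\subsection{Proof of Proposition 1}

Let $\varphi_1,\varphi_2,\varphi_3\geq0$ be supported in the ball of radius $r\geq 1$, and put
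\[
\Lambda=\sum_{g_1g_2g_3=1}\varphi_1(g_1)\varphi_2(g_2)\varphi_3(g_3).
\]
This is the sum of $\varphi_1(x^{-1}y)\varphi_2(y^{-1}z)\varphi_3(z^{-1}x)$ over the $A$-orbits of triples $(x,y,z)$. By (i) and (iii), $\Lambda\leq\sum_J\Lambda_J$. Here $J$ runs over the subsets of $S$ that occur, and $\Lambda_J$ is the same sum over the $A_J$-orbits of those triples for which $A_J$ belongs to $\CC_r(x,y)$, $\CC_r(y,z)$ and $\CC_r(z,x)$.

Fix $J$ and let $\Omega=\pi_J^{-1}(1)$. Every element of $A$ is uniquely $h\xi$ with $h\in A_J$ and $\xi\in\Omega$. For $h\in A_J$ define an $\Omega\times\Omega$ matrix $\Phi_i(h)$. Its $(\xi,\eta)$ entry is $\varphi_i(\xi^{-1}h\eta)$ if $d(\xi,h\eta)\leq r$ and $A_J\in\CC_r(\xi,h\eta)$, and is zero otherwise. By Lemma \ref{parab}(c), $\Phi_i(h)=0$ when $|h|>r$. Let $\psi_i(h)$ be the Hilbert--Schmidt norm of $\Phi_i(h)$. Then
\[
\|\psi_i\|_2^2=\sum_{|g|\leq r}\varphi_i(g)^2\,\big|\CC_r(1,g)\cap A/A_J\big|\leq P(r)\|\varphi_i\|_2^2
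\]
and
\[
\Lambda_J=\sum_{h_1h_2h_3=1}\operatorname{tr}\big(\Phi_1(h_1)\Phi_2(h_2)\Phi_3(h_3)\big)\leq\sum_{h_1h_2h_3=1}\psi_1(h_1)\psi_2(h_2)\psi_3(h_3).
\]
Since $A_J$ has RD, we obtain a polynomial bound for $\Lambda/\prod\|\varphi_i\|_2$. Hence there are constants $c,k\geq1$ such that
\[\tag{1}
\|\varphi*\psi\|_2\leq c\,r^k\|\varphi\|_2\|\psi\|_2
\]
whenever both $\varphi$ and $\psi$ are supported in the ball of radius $r$.

It is standard that (1) implies RD. Let $\theta_0=\varphi^**\varphi$ and $\theta_{n+1}=\theta_n*\theta_n$. The canonical trace is faithful, so the norm of convolution by $\theta_0$ is $\lim\|\theta_n\|_2^{1/2^n}$. By (1), this limit is at most
\[
\|\theta_0\|_2\prod_{n\geq0}\big(c\,(2^{n+1}r)^k\big)^{2^{-n-1}}\leq 4^kc^2r^{2k}\|\varphi\|_2^2 .
\]
So convolution by $\varphi$ has norm at most $2^kc\,r^k\|\varphi\|_2$.\hfill$\Box$

\section{The complex $X_t$}

\subsection{Links}

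By Lemma \ref{parab}(a),
\[
V\cap E=A_C,\quad V\cap F_a=\gen a\times A_{C_a},\quad E\cap F_a=\gen t\times A_{C_a},
\]
and $V\cap E\cap F_a=A_{C_a}$. We identify a simplex with the intersection of its vertices, which is a coset of one of these groups when the simplex is not a vertex.

The triangles $\{V,E,F_a\}$, glued along the edge $\{V,E\}$, form a simply connected strict fundamental domain for the action of $A$. Every defining relation of $A$ involves only generators of one of the groups $V,E,F_a$. Thus $A$ is the direct limit of the associated simple complex of groups, and $X$ is simply connected \cite[II.12.20]{BH}.

\emph{The link of $E$} is complete bipartite, since $t^iA_C$ and $h(\gen t\times A_{C_a})$ both contain $t^ih$ for $h\in A_C$. Its cycles have at least four edges, each of length $\pi/2$.

\emph{The link of $F_a$} is the graph whose vertices are the cosets of $\gen a$ and of $\gen t$ in $A_{\{a,t\}}$, and whose edges are the elements of this group. By Lemma \ref{dihedral}(a), its cycles have at least $2m(a,t)\geq8$ edges, each of length $\pi/4$. A cycle with 8 edges can occur only if $m(a,t)=4$.

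For a vertex $\rho$ of \emph{the link of $V$} write $\bar\rho=\rho\cap V$. This is a coset of $A_C$ or of some $\gen a\times A_{C_a}$. Put
\[
X^a=X_a\big(A_{C\cup\{a\}}\big).
\]
The $V$-vertices of $X^a$ are the cosets of $A_C$, and its $E$-vertices are the cosets of $\gen a\times A_{C_a}$. Consider a path in $\Lk V$ all of whose $F$-vertices have type $a$. After a translation, the map $\rho\mapsto\bar\rho$ identifies it with a path in $X^a$. This identification turns kind $E$ into kind $V$, and kind $F$ into kind $E$. We suppress the translation from the notation.

Let $e_0,f_1,e_1,\dots,f_n,e_n=e_0$ be a cycle in $\Lk V$, with $f_i$ of type $a_i$. Choose $g_i\in\bar e_{i-1}\cap\bar f_i$. There are $k_i\neq0$ with $g_ia_i^{k_i}\in\bar e_i$, and $h_i\in A_C$ with $g_{i+1}=g_ia_i^{k_i}h_i$, indices being taken modulo $n$. Thus
\[\tag{2}
a_1^{k_1}h_1\cdots a_n^{k_n}h_n=1 .
\]
If $a_i=a_{i+1}$ then $h_i\notin A_{C_{a_i}}$, because $f_i\neq f_{i+1}$. No type occurs exactly once in (2), since $a^k\notin A_{S-a}$.

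\subsection{Short cycles and the proof of Theorem A}

\begin{lemma}\label{short}
Suppose that $X$ satisfies the conclusion of Theorem A.
\begin{itemize}
\item[(a)] A cycle in the subgraph spanned by the $V$- and $E$-vertices has at least 8 edges. The same holds for the $F$- and $E$-vertices.
\item[(b)] A cycle with 8 edges in the first subgraph lies in the link of an $F$-vertex, whose type $a$ satisfies $m(a,t)=4$.
\item[(c)] If $h\in A_{S-t}$, $k,l\neq0$ and $t^kht^l\in A_{S-t}$, then $h\in A_{\{t\}^\perp}$.
\end{itemize}
\end{lemma}

\begin{proof}
Fill the cycle with a reduced diagram. It is a disc, because the cycle is embedded. The two boundary neighbours of a boundary vertex have the same kind. So the angle is at least $\pi$ at a boundary $E$-vertex and at least $\pi/2$ at a boundary node. Gauss--Bonnet gives at least four nodes, which is (a).

If there are exactly four, every boundary vertex lies in exactly two triangles of the diagram. Then the triangles on consecutive boundary edges have the same $F$-vertex. This gives (b).

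In (c), the path $V,\,E,\,t^kV,\,t^khE,\,V$ is closed and $t^kV\neq V$. By (a) we have $t^khE=E$, so $h\in V\cap E$.
\end{proof}

\noindent{\bf Proof of Theorem A.} It remains to show that $n\geq4$ in (2). We use induction on $|S|$. If two types occur, then each occurs at least twice and we are done. If only the type $a$ occurs, the cycle is a cycle of $V$- and $E$-vertices in $X^a$. Theorem A holds for $X^a$ by induction, so Lemma \ref{short}(a) applies.\hfill$\Box$

\medskip
Since $t$ was arbitrary, Lemma \ref{short}(c) holds with any generator in place of $t$.

\section{Taut paths}

\subsection{Flips}

\begin{lemma}\label{corner}
Suppose that a taut path can be pushed off a vertex $\sigma$, along the path $\rho_0,\dots,\rho_n$ in $\Lk\sigma$. Then $\sigma$ is a node and $n=3$.
\end{lemma}

\begin{proof}
If $\sigma$ is an $E$-vertex, its two neighbours on the path are distinct and of the same kind. They are at distance at least $\pi$ in the link. So $\sigma$ is a node and $n\leq3$. We show that for $n\leq2$ the two steps at $\sigma$ can be replaced by something lighter. Recall that two nodes of different kinds with a common $E$-neighbour are adjacent.

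If $n=0$, the two steps can be deleted or replaced by one axial step. If $n=1$, they can be replaced by one diagonal step. If $n=2$ and both steps are diagonal, they can be replaced by the axial step $\rho_0,\rho_1,\rho_2$, and $2<2\sqrt2$. If $n=2$ and both are axial, their outer ends are adjacent to the node $\rho_1$, and $2\sqrt2<4$.
\end{proof}

In this situation the two steps at $\sigma$ are, up to reversal, $\rho_0,\sigma,\rho_3,\sigma'$, the first being diagonal and the second axial. A \emph{flip} replaces them by
\[
\rho_0,\ \rho_1,\ \rho_2,\ \sigma' ,
\]
an axial step followed by a diagonal one. The new path is again taut. A flip has three further properties.
\begin{itemize}
\item It is determined by the two old steps. The new steps can be flipped at $\rho_2$, along $\rho_1,\sigma,\rho_3,\sigma'$, and this restores the old ones.
\item It is a composition of two pushes: off $\sigma$, and then off $\rho_3$ along the edge $\rho_2,\sigma'$ of $\Lk\rho_3$.
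\item If $\sigma$ is exposed in a diagram, the flip lowers the area. Indeed, the first push removes three triangles and the second adds at most one.
\end{itemize}

\begin{lemma}\label{flips}
Any two taut paths with the same ends are related by flips. If they have $n$ steps, then at most $(n+1)^2$ nodes lie on taut paths with these ends.
\end{lemma}

\begin{proof}
Apply flips to the two paths so as to minimise the area of a diagram between them. There is then no exposed vertex, and the paths coincide by Lemma \ref{bigon}.

Let $s_1,\dots,s_n$ be the steps of a taut path, $z_i$ the end of $s_i$, and $\delta_i$ the number of diagonal steps among $s_1,\dots,s_i$. A flip \emph{at $i$} changes $s_i,s_{i+1}$ and $z_i$. It changes $\delta_i$ by $\pm1$, which we call its sign, and leaves the other $z_j$ and $\delta_j$ alone. We claim that in a shortest sequence of flips between two taut paths, all flips at a given position have the same sign. It follows that $z_i$ is determined by $(i,\delta_i)$, which proves the lemma.

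Suppose the claim is false. Choose two flips of opposite signs at the same position $i$, as close together in the sequence as possible. There is no flip at $i$ between them. Because the signs are opposite, $s_i$ is of the same sort (diagonal or axial) just after the first flip and just before the second. So the number of flips at $i-1$ between them is even. Two consecutive ones would change the sort of $s_i$ and then change it back. They would have opposite signs, contrary to our choice. Hence there is no flip at $i-1$ in between, and similarly none at $i+1$. The second flip therefore undoes the first, and both can be deleted. This is a contradiction.
\end{proof}

\noindent{\bf Proof of Theorem B(a).} A geodesic word from $x$ to $y$ gives a path from $xV$ to $yV$ with one axial step $gV,gE,gt^{\pm1}V$ for each letter $t^{\pm1}$. So a taut path has at most $2d(x,y)$ steps. By Lemma \ref{short}(a), the $E$-vertex of an axial step is determined by its two nodes. Now apply Lemma \ref{flips}.\hfill$\Box$

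\begin{lemma}\label{two}
An axial step is taut. Let $P$ be a non-backtracking path of two axial steps between $V$-vertices.
\begin{itemize}
\item[(a)] Either $P$ is taut, or $P$ lies in the link of an $F$-vertex.
\item[(b)] If both ends of $P$ are adjacent to an $F$-vertex $\phi$, then the two diagonal steps through $\phi$ form the only taut path between these ends.
\end{itemize}
\end{lemma}

\begin{proof}
The first statement follows from $2<2\sqrt2$.

(a) Choose a taut path $Q$ with the same ends as $P$, and a diagram for $PQ^{-1}$, so that the area is least. No vertex of $Q$ is exposed. If $P\neq Q$, some vertex of $P$ is exposed. It must be the middle vertex, with angle $\pi/2$. So an $F$-vertex spans triangles with the two middle edges of $P$. It also spans triangles with the outer edges, because links of $E$-vertices are complete bipartite.

(b) By Lemma \ref{short}(a), the ends of $P$ are distinct and are not joined by an axial step. So the path through $\phi$ is taut. It admits no flip, and Lemma \ref{flips} applies.
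\end{proof}

\subsection{Proof of Theorem B(b)}

Let $\sigma_0,\dots,\sigma_n$ be an edge path, and let $x\in\sigma_0$ and $y\in\sigma_n$. We call the path \emph{efficient} for $(x,y)$ if there are $g_i\in\sigma_{i-1}\cap\sigma_i$ lying in this order on a geodesic from $x$ to $y$. We prove Theorem B(b) together with the next proposition, by induction on $|S|$.

\begin{proposition}\label{fan}
Let $\rho_0,\dots,\rho_n$ be a non-backtracking path of length less than $\pi$ in $\Lk\sigma$. Let $g\in\sigma\cap\rho_0$ and $g'\in\sigma\cap\rho_n$. Then there are $g_i\in\sigma\cap\rho_{i-1}\cap\rho_i$, for $1\leq i\leq n$, which lie in this order on a geodesic from $g$ to $g'$.
\end{proposition}

\begin{proof}
There is nothing to prove if $n=0$. We may assume that $\sigma$ is $E$, $F_a$ or $V$.

\underline{Case 1}: $\sigma=E$. Here $n=1$. After translating and reversing the path if necessary, $\rho_0=V$ and $\rho_1=F_a$. Then $g\in A_C$ and $g'=t^kh$ with $h\in A_{C_a}$. Take $g_1=h$.

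\underline{Case 2}: $\sigma=F_a$. Here $n\leq3$. The edges of the path are elements $w_1,\dots,w_n$ of $A_{\{a,t\}}$. Together with the $A_{\{a,t\}}$-coordinates of $g$ and $g'$, they define a reduced word with at most four syllables. This word is geodesic by Lemma \ref{dihedral}(b). Take $g_i=w_ih$, where $h$ is the $A_{C_a}$-coordinate of $g$.

\underline{Case 3}: $\sigma=V$. Again $n\leq3$. We first show that
\[\tag{3}
|ub^l|=|u|+|l|\qquad\text{for } b\in S-t,\ u\in A_{S\setminus\{t,b\}},\ l\in\mathbb Z .
\]
For $l\neq0$, the elements $1$ and $ub^l$ lie in the two ends of an axial step of $X_b(V)$. By induction this step is efficient. So some geodesic from $1$ to $ub^l$ passes through an element $uw$ with $w\in A_{\{b\}^\perp}$. Hence $|ub^l|=|uw|+|w|+|l|\geq|u|+|l|$, which gives (3).

If both $\rho_0$ and $\rho_n$ have kind $E$, then $n=2$ and $\bar\rho_0,\bar\rho_1,\bar\rho_2$ is an axial step in some $X^a$. It is efficient by induction, and we are done.

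Otherwise we may assume that $\rho_n$ has kind $F$, say of type $b$. By induction on $n$, it is enough to find an element $g_n\in\bar\rho_{n-1}\cap\bar\rho_n$ on a geodesic from $g$ to $g'$. Write $g'=g''b^l$ with $g''\in\bar\rho_{n-1}\cap\bar\rho_n$. If $l=0$, or if $g^{-1}g''\in A_{S\setminus\{t,b\}}$, we take $g_n=g''$, using (3) in the second case.

In the remaining case $n\geq2$, the vertex $\rho_{n-2}$ has type $b$, and $g\notin\rho_{n-1}$. Then
\[
P:\quad gA_C,\ \bar\rho_{n-2},\ \bar\rho_{n-1},\ \bar\rho_n,\ g'A_C
\]
is a non-backtracking path of two axial steps in $X^b$. If $P$ is taut, then it is efficient by induction, and this provides $g_n$.

If not, Lemma \ref{two} gives an $F$-vertex $\phi$ of $X^b$ whose link contains $P$, and the path $gA_C,\phi,g'A_C$ is taut. By induction, some geodesic from $g$ to $g'$ passes through $u_1\in gA_C\cap\phi$ and then through $u_2\in\phi\cap g'A_C$. We now apply the proposition twice in $X^b$. At the vertex $g'A_C$, with the path $\phi,\bar\rho_n$, it gives $u_3\in\phi\cap\bar\rho_n$ on a geodesic from $u_2$ to $g'$. At the vertex $\phi$, with the path $gA_C,\bar\rho_{n-2},\bar\rho_{n-1},\bar\rho_n$, it gives $g_n\in\bar\rho_{n-1}\cap\bar\rho_n$ on a geodesic from $u_1$ to $u_3$. This element lies on a geodesic from $g$ to $g'$.
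\end{proof}

\noindent{\bf Proof of Theorem B(b).} By Proposition \ref{fan}, pushes preserve efficiency, and therefore so do flips. The path from $xV$ to $yV$ given by a geodesic word is efficient for $(x,y)$.

Choose an efficient path $P$ and a taut path $Q$ from $xV$ to $yV$, and a diagram for $PQ^{-1}$. Make the choice so that the area is least and, subject to this, $P$ is shortest. An exposed vertex on $Q$ would allow a flip lowering the area. An exposed vertex on $P$ would allow a push which lowers the area or shortens $P$. Hence $P=Q$ by Lemma \ref{bigon}. So one taut path is efficient, and by Lemma \ref{flips} all of them are.\hfill$\Box$

\section{Hinges and residues}

\subsection{Definition}

\begin{definition}
An axial step $f,e,f'$ between $F$-vertices is a \emph{hinge} if, for some $g\in A$, it has one of the following forms:
\begin{itemize}
\item[(I)] $gF_a,\ gE,\ gF_b$, where $m(a,b)=2$. We put $J=\{t,a,b\}$.
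\item[(II)] $gF_a,\ gE,\ gc^jF_a$, where $c\in C$, $m(a,c)=4$ and $j\neq0$. We put $J=\{t,a,c\}$.
\end{itemize}
The \emph{residue} of the hinge is the coset $gA_{J\cup J^\perp}$. It is \emph{Euclidean} if $J$ is a Euclidean triple.
\end{definition}

The reverse of a hinge is a hinge with the same residue. Replacing $g$ by $gt^i$, we may take $g$ in any prescribed $V$-vertex adjacent to $e$.

\begin{lemma}
The set $J$ and the residue depend only on the hinge.
\end{lemma}

\begin{proof}
In form (I), $g$ is determined modulo $F_a\cap E\cap F_b=\gen t\times A_{J^\perp}$.

In form (II), suppose that $(g,c,j)$ and $(g_1,c_1,j_1)$ give the same hinge. Then $g_1=gt^iu$ with $u\in A_{C_a}$, and $uc_1^{j_1}=c^ju'$ with $u'\in A_{C_a}$. Since $c\notin C_a$ and $c^j\notin A_{S-c}$, we have $c_1=c$. Lemma \ref{short}(c), applied to $c^{-j}uc^{j_1}=u'$, shows that $u\in A_{C_a}\cap A_{\{c\}^\perp}=A_{J^\perp}$.
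\end{proof}

\subsection{Flat vertices}

\begin{lemma}\label{flat}
Let $e_0,f_1,e_1,\dots,f_4,e_4=e_0$ be a cycle in the link of a $V$-vertex. Then the four steps $f_i,e_i,f_{i+1}$ are hinges, with the same set $J$ and the same residue. If each $\Lk f_i$ contains a cycle with 8 edges, this residue is Euclidean.
\end{lemma}

\begin{proof}
We may assume that the vertex is $V$. We use the notation of (2).

\underline{Case 1}: all the $f_i$ have type $a$. Apply Lemma \ref{short}(b) in $X^a$. It gives $c\in C$ with $m(a,c)=4$ and, for $J=\{t,a,c\}$, a coset $\phi$ of $A_{\{a,c\}}\times A_{J^\perp}$ which meets every $\bar f_i\cap\bar e_i$ and every $\bar e_i\cap\bar f_{i+1}$. Choose $g$ and $g'$ in these two intersections with $\phi$. Then $g^{-1}g'\in\gen c\times A_{J^\perp}$. So $f_i,e_i,f_{i+1}$ is a hinge of form (II), and its residue is $\phi A_{J\cup J^\perp}$ for every $i$.

\underline{Case 2}: two types $a,b$ occur, each of them twice. They alternate. Indeed, if $a_1=a_2=a$, then (2) gives $a^{k_1}h_1a^{k_2}\in A_{S-a}$, and Lemma \ref{short}(c) gives $h_1\in A_{C_a}$, which is false.

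So let $a_1=a_3=a$. By (2) and Lemma \ref{short}(c), $h_1b^{k_2}h_2\in A_{\{a\}^\perp}$. This forces $m(a,b)=2$, as otherwise $b^{k_2}\in A_{S-b}$. It also shows that
\[\tag{4}
g^{-1}g'\in A_{\{a\}^\perp}\qquad\text{for all } g\in\bar f_1\cap\bar e_1,\ g'\in\bar e_2\cap\bar f_3 .
\]
Proposition \ref{fan}, for the path $e_1,f_2,e_2$, gives $g''\in\bar e_1\cap\bar f_2$ on a geodesic from $g$ to $g'$. By (4) and Lemma \ref{parab}(b), $g^{-1}g''\in A_{\{a\}^\perp}\cap A_C=A_{C_a}$. Hence $g''\in f_1\cap e_1\cap f_2$, and $f_1,e_1,f_2$ is a hinge of form (I). By symmetry, so are the other three steps.

Finally choose $g\in\bar f_1\cap\bar e_1\cap\bar f_2$ and $g'\in\bar f_2\cap\bar e_2\cap\bar f_3$. By (4),
\[
g^{-1}g'\in A_{\{a\}^\perp}\cap(\gen b\times A_{C_b})\subseteq A_{J\cup J^\perp}.
\]
So consecutive hinges have the same residue.

Under the last hypothesis $m(a_i,t)=4$ for all $i$, and $J$ is a Euclidean triple in both cases.
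\end{proof}

Let $v$ be a $V$-vertex and let $e,e'$ be $E$-vertices adjacent to it. We say that $(e,v,e')$ \emph{sees} a residue $R$ if $\Lk v$ contains a non-backtracking path $e,f,e'',f',e'$ such that $f,e'',f'$ is a hinge with residue $R$.

\begin{lemma}\label{sees}
A triple $(e,v,e')$ sees at most $|S|^2$ residues.
\end{lemma}

\begin{proof}
Assume that $v=V$. We show that the types of $f$ and $f'$ determine $R$. Write the hinge in form (I) or (II) with $g\in V$.

In form (I), $e=ga^kE$ and $e'=gb^lE$ with $k,l\neq0$. Suppose that $g_1,k_1,l_1$ give the same $e$ and $e'$. Then $g_1a^{k_1}=ga^kh$ and $g_1b^{l_1}=gb^lh'$ with $h,h'\in A_C$, whence
\[
a^{-k_1}b^{l_1}=h^{-1}a^{-k}b^lh' .
\]
It follows that $a^{k_1}h^{-1}a^{-k}\in A_{S-a}$. Since $a$ and $b$ commute, it also follows that $b^{-l_1}h^{-1}b^l\in A_{S-b}$. By Lemma \ref{short}(c), $h\in A_{C_a}\cap A_{C_b}=A_{J^\perp}$. So $g_1\in gA_{J\cup J^\perp}$.

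In form (II), $\bar e=ga^kA_C$ and $\bar e'=gc^ja^lA_C$. These are the ends of a non-backtracking path of two axial steps in $X^a$. Both are adjacent to the $F$-vertex $\phi=g(A_{\{a,c\}}\times A_{J^\perp})$ of $X^a$. By Lemma \ref{two}(b), $\phi$ is determined by $\bar e$ and $\bar e'$. Hence so are $c$ and $R=\phi A_{J\cup J^\perp}$.
\end{proof}

\section{Flat triangles and the proof of Theorem C}

\subsection{Counting flat triangles}

Let $T_k$ be the subcomplex $\{(i,j):0\leq j\leq i\leq k\}$ of $\mathbb T$. It has $k^2$ triangles. A \emph{flat triangle of size $k$} is a reduced diagram $T_k\to X$. Its \emph{hypotenuse} is the path through the points $(i,i)$, and its \emph{base} is the path through the points $(i,0)$.

A simplex of $X$ is \emph{$\lambda$-near} to $x\in A$ if, as a coset, it contains an element at distance at most $\lambda$ from $x$. The faces of such a simplex are also $\lambda$-near to $x$.

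\begin{lemma}\label{count}
Let $x\in A$.
\begin{itemize}
\item[(a)] If all edges of the hypotenuse and base of a flat triangle of size $k$ are $\lambda$-near to $x$, then all its simplices are $2^{k^2}\lambda$-near to $x$.
\item[(b)] There are at most $(2\lambda+1)^k$ flat triangles of size $k$ which have a given hypotenuse and all of whose simplices are $\lambda$-near to $x$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Suppose that two edges at a vertex $\sigma$ are $\mu$-near to $x$, and are joined in $\Lk\sigma$ by a non-backtracking path of length less than $\pi$. By Proposition \ref{fan}, each triangle along that path contains a point of a geodesic whose ends are within $\mu$ of $x$. So these triangles are $2\mu$-near to $x$.

Let $U$ be the union of the triangles of $T_k$ that have not yet been treated. Choose the vertex $(i,j)$ of $U$ which minimises $i+j/(k+1)$. Then $i<k$. A maximal arc of triangles of $U$ around this vertex has angle less than $\pi$. Each of the two edges bounding the arc lies on the hypotenuse, on the base, or on a triangle already treated. So the previous paragraph applies to the arc. After at most $k^2$ such steps $U$ is empty.

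(b) The first edge of the hypotenuse is a coset $g(\gen a\times A_{C_a})$. The triangles containing it are the cosets $ga^lA_{C_a}$, $l\in\mathbb Z$. Those with indices $l$ and $l'$ are at distance at least $|l-l'|$ from each other. Hence there are at most $2\lambda+1$ choices for the image of $(1,0)$.

For $i=1,\dots,k-1$ in turn, the points
\[
(i,i-1),\quad(i+1,i-1),\quad(i+1,i),\quad(i+1,i+1)
\]
give a non-backtracking path of length $3\pi/4$ in the link of the image of $(i,i)$. The ends of this path are already known, so the path is determined. We have now determined the images of all $(i,j)$ with $i-j\leq2$. If $k>2$, what remains is a flat triangle of size $k-2$ with known hypotenuse, and we use induction.
\end{proof}

\subsection{The sets $\CC_r(x,y)$}

Let $r\geq1$ and $d(x,y)\leq r$. Let $\NN_r(x,y)$ be the set of vertices of $X$ that lie
\begin{itemize}
\item on a taut path between $xV$ and $yV$, or
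\item in a flat triangle of size at most 8 whose hypotenuse, in either direction, is a subpath of such a taut path, and whose simplices are all $2^{65}r$-near to $x$.
\end{itemize}
Let $\CC_r(x,y)$ consist of
\begin{itemize}
\item the members of $\NN_r(x,y)$,
\item the Euclidean residues of hinges with all three vertices in $\NN_r(x,y)$, and
\item the Euclidean residues seen by triples $(e,v,e')$ of vertices in $\NN_r(x,y)$.
\end{itemize}
Property (i) of Theorem C is clear. By Theorem B(a) there are only polynomially many possible hypotenuses. By Lemma \ref{count}(b), $|\NN_r(x,y)|$ is therefore bounded by a polynomial in $r$. Together with Lemma \ref{sees}, this gives (ii).

\subsection{Proof of Theorem C}

It remains to prove (iii). Let $x,y,z$ be pairwise at distance at most $r$. Choose taut paths from $xV$ to $yV$, from $yV$ to $zV$ and from $zV$ to $xV$, and a diagram bounded by them, so that the area is least. The diagram is reduced. It has no exposed vertex, since a flip there would lower the area.

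If the three paths have a common vertex, that vertex belongs to all three sets $\CC_r$. Otherwise, by Lemma \ref{trigon}, the diagram contains a dart $\Delta=\Delta(p,q)$ with one side on each path. Let $\NN_1,\NN_2,\NN_3$ be the sets $\NN_r$ of the paths containing, respectively, the side from $(0,0)$ to $(p,p)$, the horizontal side, and the third side. Let $\CC_1,\CC_2,\CC_3$ be the corresponding sets $\CC_r$. We use the same notation for a point of $\Delta$ and its image in $X$.

By Theorem B(b), every boundary edge of $\Delta$ is $2r$-near to each of $x,y,z$. For $1\leq k\leq p$, the dart contains the flat triangle $T_k$. For $1\leq k\leq q$, it contains the mirror image $T_k'$ of $T_k$ with vertices $(p+q,0)$, $(p+q-k,0)$ and $(p+q-k,k)$. The hypotenuses and bases of these flat triangles lie on the boundary of $\Delta$. So Lemma \ref{count}(a) shows:
\[\tag{5}
\text{for $k\leq8$, the vertices of $T_k$ lie in $\NN_1$ and those of $T'_k$ lie in $\NN_3$.}
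\]

\underline{Case 1}: $p\leq8$. The vertex $(p,0)$ lies on the horizontal side and in $T_p$. It lies on the third side if $q=0$, and in $T'_q$ if $q>0$. By (5) it belongs to $\NN_1\cap\NN_2\cap\NN_3$.

\medskip
\underline{Case 2}: $p\geq9$. The link in $\Delta$ of an interior node maps to a non-backtracking closed path with 8 edges, which is a cycle by Theorem A. So Lemma \ref{flat} assigns a residue to each interior $V$-vertex of $\Delta$.

Two interior $V$-vertices joined by an axial step in $\Delta$ share a hinge, and hence have the same residue. Any two interior $V$-vertices are joined by a chain of such steps: move vertically down to the lowest interior row of $V$-vertices, and then move along that row. Therefore they all have the same residue $R$.

One of the points $(6,2)$ and $(7,3)$ is a $V$-vertex, and its four $F$-neighbours are interior. By Lemma \ref{flat}, $R$ is Euclidean. We show that $R$ belongs to each $\CC_i$.

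\emph{The first side.} One of the points $(4,2)$ and $(3,1)$ is a $V$-vertex. It is interior to $T_5$. So $T_5$ contains a hinge with residue $R$, and $R\in\CC_1$ by (5).

\emph{The horizontal side.} Its nodes all have the same kind. Suppose that this kind is $F$. Then $(5,1)$ is an interior $V$-vertex, and $(4,0),(5,0),(6,0)$ is one of its hinges. Suppose that the kind is $V$. Then $(6,2)$ is an interior $V$-vertex, and $(5,1),(6,1),(7,1)$ is one of its hinges. In this case the triple $(5,0),(6,0),(7,0)$ sees $R$. Either way $R\in\CC_2$.

\emph{The third side.} If $q\geq5$, we argue as for the first side, using $T'_5$. If $q\leq4$, the third side contains the points $(p,j)$ for $4\leq j\leq7$, and the points $(p-1,j)$ and $(p-2,j)$ are interior for $j=5,6$. If the nodes on the line $i=p$ have kind $F$, choose $j\in\{5,6\}$ so that $(p,j)$ is an $E$-vertex. Then $(p,j-1),(p,j),(p,j+1)$ is a hinge of the interior $V$-vertex $(p-1,j)$. If the nodes have kind $V$, choose $j\in\{5,6\}$ so that $(p,j)$ is a node. Then the same triple sees the residue of $(p-2,j)$. Either way $R\in\CC_3$.

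This proves Theorem C, and with it the Main Theorem.\hfill$\Box$

\end{document}
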